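\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ptl}{\partial}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
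\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\begin{document}

\begin{center}{\Large\bf Structure of Simple Lie Algebras of Vector Fields}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Many families of simple Lie algebras generalizing the four Cartan series have been constructed. We determine all simple Lie algebras of vector fields in finitely many variables over a field of characteristic $0$, assuming no grading, topology or finite generation. Such an algebra is either finite-dimensional over its centroid, or it is the Witt, special, Hamiltonian or contact algebra of a geometric structure on a derivation-simple commutative algebra. The commutative algebra and the structure are unique. In particular, this classifies the infinite-dimensional simple complex Lie algebras that have a proper subalgebra of finite codimension.
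\end{abstract}

\section{Introduction}

A {\it formal vector field} in $n$ variables is a continuous derivation of the algebra of formal power series. These fields form the Lie algebra $W_n$, and those that preserve a volume form, a symplectic form or a contact distribution form the subalgebras $S_n$, $H_n$ and $K_n$. By a theorem of Cartan (cf.~[Gu]), the four series exhaust the infinite-dimensional simple Lie algebras of complex formal vector fields that are {\it closed} in the formal topology.

There are far more simple Lie algebras of vector fields that are not closed. The vector fields on a smooth irreducible affine variety are one example. Osborn [O], Osborn and Zhao [OZ], and Xu [X] built successively larger families from semigroup algebras and locally-finite derivations. Their isomorphism problem was then studied one family at a time, for instance by Su, Xu and Zhang [SXZ] for the Witt type and by Su and Xu [SX] for the contact type. Two questions lie behind this work. Which simple Lie algebras of vector fields exist at all, and when are two of them isomorphic? Mathieu's classification [M] does not apply, since these algebras need not have a grading with finite-dimensional components. We answer both questions.

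Throughout, $\F$ is a field of characteristic $0$, and commutative algebras are associative and unital. We say that a Lie algebra $L$ over $\F$ has {\it finite rank} if it embeds into $\Der_\F\K$, for some field $\K\supset\F$, in such a way that
\begin{equation}\label{rank}
\dim_\K\K L<\infty .
\end{equation}
Every Lie algebra of polynomial, rational or formal vector fields in finitely many variables has finite rank. So does every Lie algebra of analytic vector fields on a connected manifold, and every simple Lie algebra with a proper subalgebra of finite codimension (cf.~[GS], [B]).

A {\it Cartan datum} $\cD$ consists of a commutative algebra $A$, a Lie algebra $T$ of derivations which is an $A$-module of finite rank and preserves no nontrivial ideal of $A$, and at most one further structure on $T$. That structure is a divergence, a symplectic form with values in a flat line bundle, or a contact distribution. Each datum has an associated Lie algebra $L(\cD)$. Our main result, Theorem \ref{main}, says the following.

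\begin{quote}{\it
The simple Lie algebras of finite rank that are infinite-dimensional over their centroids are exactly the algebras $L(\cD)$. Every isomorphism $L(\cD)\to L(\cD')$ comes from a unique isomorphism $\cD\to\cD'$.}
\end{quote}

\noindent The data include all smooth irreducible affine varieties, so one cannot expect to replace them by a list.

The main new assertion is that there are no other simple algebras. As far as we know, results of this kind were available only in rank one. Razmyslov [R2] described the simple Lie algebras with the standard identity of degree $5$, and Dzhumadil'daev [D] treated simple Lie algebras with a subalgebra of codimension one. Bell and Buzaglo [BB] and Buzaglo and Ingalls [BI] described the infinite-dimensional Lie algebras of vector fields on the line and on affine curves, up to finite codimension. In higher rank the closest work is that of Razmyslov [R3], who recovered the functions on a smooth affine variety from its vector fields by a multilinear polynomial map. That result is the prototype of the Witt case of our Lemma \ref{key}.

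Geometric structures over a commutative ring and their Lie algebras were developed by Skryabin [Sk1], [Sk2], and the twisted symplectic forms go back to Kirillov [K]. The simplicity of $L(\cD)$ in the Witt case is due to Jordan [J] (see also [Pa]). Isomorphism theorems of Pursell--Shanks type are known in many settings; see [R3], [Si], [Gr] and the work of Skryabin cited in [Gr]. We include proofs of simplicity and of the isomorphism theorem that cover all the data.

The difficulty is to produce a ring of functions from the bracket alone. By Cartan's theorem, $L$ is dense in one of the four formal algebras. A growth estimate shows that $L\ot L$ contains nonzero elements vanishing to any prescribed order on the diagonal. Suitable such elements act on tensor fields as operators of order zero, and central polynomials turn these operators into multiplications by functions. The simplicity of $L$ then forces the resulting ring to be derivation-simple and $L$ to be the whole of $L(\cD)$.

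Section 2 introduces the Cartan data and their Lie algebras. Section 3 contains seven lemmas on dense subalgebras of the formal algebras. In Section 4 we state and prove the main theorem, and we locate the algebras of [SX] in the classification.

\section{Cartan data and their Lie algebras}

Let a Lie algebra $L$ act by derivations on a commutative algebra $A$. We call $A$ {\it $L$-simple} if $0$ and $A$ are its only $L$-stable ideals. Such an algebra is a domain [Po]. An {\it $(A,L)$-module} is an $A$-module with an action of $L$ such that $X(ay)=X(a)y+aX(y)$. The {\it rank} of a module over a domain $A$ is its dimension after extension of scalars to $\Frac A$. The first part of the next lemma is essentially due to Posner [Po].

\begin{lemma}\label{ring}
Let $A$ be a domain and let $L\ne0$ be a Lie subalgebra of $\Der A$.

(1) If every nonzero $L$-stable ideal contains $L(A)$, then $A$ is $L$-simple.

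(2) Let $A$ be $L$-simple and let $N$ be an $(A,L)$-module that is finitely generated over $A$. Then $N$ has no proper $(A,L)$-submodule of the same rank. If $N$ is torsion-free of rank one, it is invertible.

(3) Let $A$ be $L$-simple and let $T=AL$ have finite rank $n$. Then the determinants $\det(X_i(t_j))_{1\le i,j\le n}$ with $X_i\in L$, $t_j\in A$ generate the unit ideal. The module $T$ is finitely generated and projective, and its dual $T^*$ is generated by the forms $da:X\mapsto X(a)$.
\end{lemma}

\begin{proof}
(1) Take $0\ne a\in L(A)$, and let $I$ be the $L$-stable ideal generated by $a$. It lies in every nonzero $L$-stable ideal, so we must show that $I=A$. Since $a\in I^2$, we can write $a=\sum c_i\,u_i(a)v_i(a)$. Here $c_i\in A$, and $u_i,v_i$ are words in a finite subset $\cX$ of $L$, with total length $|u_i|+|v_i|\le s$, say.

Applying a word $w$ in $\cX$ expresses $w(a)$ as an $A$-linear combination of products $u(a)v(a)$ with $|u|+|v|\le|w|+s$. Let $|w|\le s$ and make such a substitution $s+1$ times. Then $w(a)$ is a combination of products of $s+2$ factors, of total length at most $s+s(s+1)<(s+1)^2$. In each product at least two factors have length at most $s$. Hence the finitely generated ideal $I_0=(w(a):|w|\le s)$ satisfies $I_0=I_0^2$. As $A$ is a domain, $I_0=A$, and so $I=A$.

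(2) If $N'\subset N$ has the same rank, the annihilator of $N/N'$ is a nonzero $L$-stable ideal. If $N$ is torsion-free of rank one, the same holds for the ideal $\sum_\varphi\varphi(N)$, where $\varphi$ runs over $\Hom_A(N,A)$.

(3) The ideal generated by the determinants is nonzero, and it is $L$-stable because $YX(t)=[Y,X](t)+X(Y(t))$. After inverting a nonzero determinant, Cramer's rule shows that the $X_i$ form a basis of $T$ and the $dt_j$ form a basis of $T^*$.
\end{proof}

Let $A$ be a commutative algebra and let $T$ be a Lie subalgebra and $A$-submodule of $\Der A$. Suppose that $A$ is $T$-simple and that $T$ has finite rank $n\ge1$. A {\it Cartan datum} $\cD$ is such a pair $(A,T)$ with one of the following four structures. In each case we also define an $A$-module $M$ and an $\F$-linear map $\delta:M\to T$.

{\it Type W.} There is no further structure. We put $M=T$ and $\delta=\mathrm{id}$.

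{\it Type S} $(n\ge3)$. We are given an additive map $\dv:T\to A$ with
\[
\dv(aX)=a\dv X+X(a),\qquad \dv[X,Y]=X(\dv Y)-Y(\dv X).
\]
We put $M=\bigwedge^2_AT$ and $\delta(X\wedge Y)=[X,Y]+(\dv X)Y-(\dv Y)X$.

{\it Type H} $(n=2k)$. We are given an invertible $A$-module $P$ with a flat connection, that is, an $(A,T)$-module structure with $(aX)(p)=aX(p)$. We are also given a closed form $\omega:\bigwedge_A^2T\to P$ that induces an isomorphism $T\to\Hom_A(T,P)$. For $p\in P$ define $X_p\in T$ by $\omega(Y,X_p)=Y(p)$. Define $\dv Z\in A$ by requiring that the Lie derivative of $\omega^k$ along $Z$ be $(\dv Z)\omega^k$. We put $M=P\ot_AT$ and $\delta(p\ot Z)=X_{Z(p)+(\dv Z)p}$.

{\it Type K} $(n=2k+1\ge3)$. We are given a submodule $C\subset T$ such that $P=T/C$ is invertible. Writing $\theta:T\to P$ for the projection, we require that the Levi form $\theta([Y,Z])$ on $C$ induce an isomorphism $C\to\Hom_A(C,P)$. Each $f\in P$ then has a unique lift $X_f\in T$ with $[X_f,C]\subset C$. We put $M=P$ and $\delta(f)=X_f$.

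The Lie algebra of the datum is
\begin{equation}
L(\cD)=\delta(M).
\end{equation}
In type K it consists of all fields in $T$ that preserve $C$. In type H the $X_q$ generate $T$ over $A$ and $\delta(p\ot X_q)=[X_q,X_p]$, so $L(\cD)$ is the derived algebra of $\{X_p\mid p\in P\}$.

An {\it isomorphism} between data of the same type is an algebra isomorphism $A\to A'$ that carries $T$ onto $T'$ and respects $\dv$, $C$ or $\omega$. For $\omega$, this is understood up to an isomorphism $P\to P'$ of modules with connection, which is then unique.

Let $\E\supset\F$ be an algebraically closed field. Put $\cO=\E[[x_1,\dots,x_n]]$ and $W_n=\bigoplus\cO\ptl_i$. The {\it standard data} on $(\cO,W_n)$ have $P=\cO$, the usual divergence, and
\[
\omega=\sum_{i=1}^kdx_i\wedge dx_{k+i},\qquad \theta=dx_n-\sum_{i=1}^kx_i\,dx_{k+i}.
\]
Their Lie algebras are $\g=W_n,S_n,H_n,K_n$. For $X,Y,Z\in\g$ we have
\begin{equation}\label{brackets}
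[X,Y]=\delta(X\wedge Y)\ \text{ in type S},\qquad [X,[Y,Z]]=\delta(\omega(Y,Z)X)\ \text{ in type H}.
\end{equation}
In type H define $\xi^\sharp$, for a $1$-form $\xi$, by $\omega(Y,\xi^\sharp)=\xi(Y)$. In type K put
\[
D_0=\ptl_n,\quad D_i=\ptl_i,\quad D_{k+i}=\ptl_{k+i}+x_i\ptl_n,\quad \pi^{k+i,i}=-\pi^{i,k+i}=1\qquad(1\le i\le k),
\]
with all other $\pi^{ab}$ zero, and let $\xi^\sharp=\pi^{ab}\xi(D_a)D_b$. Repeated indices $a,b,c,d$ of $\pi$ are summed from $1$ to $2k$. Then $X_f=fD_0+(df)^\sharp$. If we identify $X_f$ with $f$, we have
\begin{equation}\label{adf}
\ad f=fD_0-D_0(f)+\pi^{ab}D_a(f)D_b,\qquad \pi^{ab}D_aD_b=-kD_0 .
\end{equation}
In types W, S, H, K the map $\delta$ is a differential operator of order $r=0,1,2,1$, respectively. Its symbol $\sigma(\xi)$ is, respectively,
\begin{equation}\label{symbols}
Y\mapsto Y,\qquad X\wedge Y\mapsto\xi(X)Y-\xi(Y)X,\qquad Y\mapsto\xi(Y)\xi^\sharp,\qquad f\mapsto f\xi^\sharp .
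\end{equation}
We call an $\F$-subalgebra $L$ of $\g$ {\it dense} if $\E L$ is dense in the formal topology.

\begin{lemma}\label{chart}
Let $\cD$ be a Cartan datum, $\fm$ a maximal ideal of $A$, and $\E$ an algebraic closure of $A/\fm$. There is an embedding $A\to\cO$ lifting $A\to\E$ such that extension of scalars turns $\cD$ into a standard datum and $L(\cD)$ into a dense subalgebra of $\g$. Moreover $A\cdot L(\cD)=T$. In particular, $A$ is $L(\cD)$-simple.
\end{lemma}

\begin{proof}
Choose a determinant $\det(X_i(t_j))\notin\fm$. After inverting it, $T$ has a basis $\ptl/\ptl t_j$ dual to the $dt_j$. These fields commute, because their brackets kill every $t_j$. The Taylor map
\[
a\mapsto\sum_\alpha\Big(\frac{\ptl^{\alpha}a}{\ptl t^\alpha}\bmod\fm\Big)\frac{x^\alpha}{\alpha!}
\]
is a homomorphism $A\to\cO$. Its kernel is $T$-stable, hence zero. It sends $t_j$ to $x_j$ plus a constant, so $\E A$ is dense in $\cO$ and $\cO\ot_AT=W_n$.

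By the formal Poincar\'e lemma, $\dv$ becomes the divergence of a volume form in type S, and $\cO\ot_AP$ has a horizontal generator in type H. A change of coordinates makes the structure standard; in types H and K this is the formal Darboux theorem. The map $\delta$ is continuous and commutes with $\g$. The module $M$ is stable under $T\cap\g$ and spans a dense subspace of $\cO\ot_AM$. So $\delta(M)$ is a dense subalgebra of $\g$. In particular it spans $T/\fm T$. This holds for every $\fm$, so $A\cdot L(\cD)=T$.
\end{proof}

\section{Lemmas}

In this section $L$ is a dense subalgebra of $\g=W_n,S_n,H_n$ or $K_n$, not necessarily simple. Here we count $W_1$ as $K_1$, with $k=0$ and $C=0$, so that type W means $n\ge2$.

Let $\K$ be an algebraic closure of $\Frac\cO$. The $\ptl_i$ extend to $\K$, with field of constants $\E$. Put $V=\bigoplus\K\ptl_i$, and extend $\dv,\omega,C,\delta$ to $V$. Duals and tensor products are taken over $\K$ unless another field is indicated.

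\begin{lemma}\label{transfer}
(1) The jets of any given order of the elements of $L$ and of $\g$ have the same $\K$-span. Hence a multilinear differential operator with coefficients in $\K$ that vanishes on $L$ vanishes on $\g$.

(2) If $X_i,Y_i\in L$ and $\sum\ad X_i\ad Y_i=0$ on $L$, then $\sum\xi(X_i)\xi(Y_i)=0$ for all $\xi\in V^*$.

(3) If $L$ is simple, its centroid $\F_1$ acts as a subfield of $\E$, and $\E\ot_{\F_1}L\to\g$ is injective.
\end{lemma}

\begin{proof}
(1) The $\cO$-span of the jets of $L$ is a submodule of a free $\cO$-module of finite rank. It is therefore closed, and it contains the jets of $\g$.

(2) The operator $Q=\sum\ad X_i\ad Y_i$ kills $\g$ by (1). On $V$, and on $V/C$ in type K, its second order symbol is the scalar $q(\xi)=\sum\xi(X_i)\xi(Y_i)$. Let $\ell\ne0$ be an $\E$-linear form in the $x_i$. There is a constant $v\ne0$, in $V$ or $V/C$ respectively, with $\ell^jv\in\g$ for all $j$. Then $2q(d\ell)v=[[Q,\ell],\ell]v=0$. Hence $q=0$.

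(3) Let $z\in\F_1$. Since $\ad(zX)\ad Y=\ad X\ad(zY)$, part (2) gives $(zX)\cdot Y=X\cdot(zY)$ in the symmetric algebra of $V$. By unique factorization, $z$ is multiplication by some $c\in\K$. The equation $[X,cY]=c[X,Y]$ gives $c\in\E$. Finally, $\E\ot_{\F_1}L$ is simple, so it embeds into $\g$.
\end{proof}

For $X=\sum X^i\ptl_i$ let $\nabla X\in\mathfrak{gl}(V)$ be the map $Z\mapsto\sum Z(X^i)\ptl_i$. The field $X$ acts on tensors by the Lie derivative $\sum X^i\ptl_i-\rho(\nabla X)$, where $\rho$ is the natural action of $\mathfrak{gl}(V)$. Put
\[
\fr=\Big\{\sum a_j\nabla X_j\ \Big|\ a_j\in\K,\ X_j\in L,\ \sum a_jX_j=0\Big\}.
\]
Every $L$-stable $\K$-subspace of a tensor space is $\fr$-stable. By Lemma \ref{transfer}(1), $\fr$ is the linear isotropy algebra of $\g$. So it is $\mathfrak{gl}(V)$, $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$ in types W, S, H. In type K it is the stabilizer of $C$ and of the Levi form $\bigwedge^2C\to V/C$. Let $\fs$ be $\mathfrak{sl}(V)$, $\mathfrak{sl}(V)$, $\mathfrak{sp}(V)$, $\mathfrak{sp}(C)$ in the four types.

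By an {\it irreducible module} we mean one of the following spaces, with $L$ acting by Lie derivatives:
\begin{itemize}
\item in types W and S, an irreducible $GL(V)$-summand of a tensor space, defined over $\mathbb{Q}$;
\item in type H, a symmetric power $S^hV$;
\item in type K, a nonzero space $U_{h,s}=S^hC^*\ot(V/C)^{\ot(2-s)}$.
\end{itemize}
These spaces are irreducible under $\fs$. The highest root vectors of $\fs$ are the operators $e=v\ot\xi$ with $\xi(v)=0$ in types W and S. In types H and K they are given by $e=\xi^\sharp\ot\xi$. We call an irreducible module {\it large} if $\rho(e)^2\ne0$ on it. Equivalently, its highest weight takes a value at least $2$ on the coroot of the highest root.

Next we filter tensors by their order of vanishing on the diagonal. Let $\cV$ be $V$ or $V/C=\K$. Let $\cF_m(\cV)$ be the set of $u=\sum X_i\ot Y_i\in\cV\ot_\F\cV$ such that $\sum X_i\ot\ptl^\alpha Y_i=0$ in $\cV\ot\cV$ for $|\alpha|<m$. The {\it leading term} $\lambda_m(u)\in S^mV^*\ot\cV\ot\cV$ is the symmetric form
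\[
\lambda_m(u)(\ptl_{j_1},\dots,\ptl_{j_m})=\sum X_i\ot\ptl_{j_1}\cdots\ptl_{j_m}Y_i .
\]
For $u\in\cF_m$ the Leibniz rule gives
\begin{equation}\label{leibniz}
\sum\ptl^\beta X_i\ot\ptl^\alpha Y_i=(-1)^{|\beta|}\sum X_i\ot\ptl^{\alpha+\beta}Y_i\qquad\text{if }|\alpha|+|\beta|\le m .
\end{equation}
It also shows that $\cF_m$ is stable under the diagonal action of $\g$ and that $\lambda_m$ is equivariant. If $Q$ is a differential operator of order $j\le m$ with symbol $\sigma_Q$, then $1\ot Q$ maps $\cF_m$ into $\cF_{m-j}$. On leading terms it acts by the $\K$-linear map
\begin{equation}\label{lower}
\xi^m\ot\tau\mapsto\xi^{m-j}\ot(1\ot\sigma_Q(\xi))\tau .
\end{equation}
By \eqref{leibniz} the same holds for $Q\ot1$, with the sign $(-1)^j$. We write $\widehat u=\sum X_iY_i$ for the product in the enveloping algebra.

\begin{lemma}\label{formulas}
(1) For $u\in\cF_2(V)$, the action of $\widehat u$ on tensors is $\K$-linear. It is the image of $\lambda_2(u)$ under the $\K$-linear map
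\begin{equation}\label{op2}
\xi^2\ot v\ot w\mapsto-\xi(v)\rho(w\ot\xi)-\rho(v\ot\xi)\rho(w\ot\xi).
\end{equation}

(2) For $u\in\cF_1(V)$, the operator $\widehat u$ on $V$ has order at most $1$. Its symbol at $\eta\in V^*$ is the image of $\lambda_1(u)$ under the $\K$-linear map
\begin{equation}\label{op1}
\xi\ot v\ot w\mapsto\xi(v)\eta(w)\,\mathrm{id}+(\eta(w)v-\eta(v)w)\ot\xi .
\end{equation}

(3) In type K, let $u\in\cF_2(V/C)$ and $p_{ij}=\lambda_2(u)(D_i,D_j)$. On $V/C$ we have
\begin{equation}\label{opK}
\begin{split}
\widehat u={}&-\pi^{ab}\pi^{cd}p_{ac}D_bD_d+\pi^{cd}\big((k+3)p_{0c}+\pi^{ab}D_a(p_{bc})\big)D_d\\
&-(k+2)p_{00}-\pi^{ab}D_a(p_{b0}).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Multiply two Lie derivatives and use \eqref{leibniz}. The coefficients of order $2-j$ involve exactly $j$ derivatives of $u$. In (1) there remain the terms $-\rho(\sum_jX^j\ptl_j\nabla Y)+\rho(\nabla X)\rho(\nabla Y)$. In (2) the symbol is made of the terms $\eta(\nabla Y(X))-\eta(X)\nabla Y-\eta(Y)\nabla X$. These give \eqref{op2} and \eqref{op1}.

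For (3) write $u=\sum f_i\ot g_i$ and $\langle Q|Q'\rangle=\sum Q(f_i)Q'(g_i)$. Then $\langle1|D_iD_j\rangle=-\langle D_i|D_j\rangle=p_{ij}$, and \eqref{adf} gives
\[
\pi^{ab}\langle D_a|D_bD_j\rangle=\pi^{ab}D_a(p_{bj})+kp_{0j}.
\]
Expand the first factor of $\sum\ad f_i\ad g_i$ by \eqref{adf}. Its first two summands each contribute $-p_{00}+\pi^{cd}p_{0c}D_d$. Since $\pi^{ab}p_{ab}=0$, the third contributes
\[
\pi^{ab}\big(-\langle D_a|D_bD_0\rangle+p_{0a}D_b+\pi^{cd}\langle D_a|D_bD_c\rangle D_d-\pi^{cd}p_{ac}D_bD_d\big).
\]
The sum is \eqref{opK}.
\end{proof}

Let $U$ be a direct sum of irreducible modules. Denote by $R(U)$ the ring of $\K$-linear operators on $U$ that are induced by elements of the enveloping algebra $\cU(L)$. Denote by $J(U)\subset\K$ its subring of scalar operators. Both rings are $L$-stable, and
\begin{equation}\label{Jmodule}
\text{every $L$-stable $\F$-subspace of $U$ is a $J(U)$-module.}
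\end{equation}
We shall use the theorem of Formanek [F] and Razmyslov [R1]: for each $d$ there is a multilinear polynomial over $\mathbb{Z}$ whose values on $d\times d$ matrices are scalar and not all zero. Such a {\it central polynomial} vanishes on matrices of smaller size.

\begin{lemma}\label{scalars}
Let $U$ be an irreducible module.

(1) A nonzero $\fs$-stable subalgebra of $\End_\K U$, not assumed unital, is $\K$ or $\End_\K U$.

(2) If a nonzero $\K$-linear map $\varphi:V\to\End_\K U$ sends $L$ into $R(U)$, then $J(U)\not\subset\E$.

(3) Let $J\not\subset\E$ be an $L$-stable subalgebra of $\K$, and put $\K_1=\Frac J$. Then $dJ$ spans $V^*$, and $V_1=\K_1L$ is an $L$-stable $\K_1$-form of $V$. With respect to this form, $\fr$, the subspace $C$, the kernel of $\omega$ on $\bigwedge^2V$, and the irreducible modules are defined over $\K_1$.
\end{lemma}

\begin{proof}
(1) Let $B$ be such a subalgebra. Derivations preserve its radical, so the radical maps $U$ onto a proper submodule and is zero. Derivations kill the center of the semisimple algebra $B$, so this center is $\K$ by Schur's lemma. Thus $B$ is a matrix algebra. Its derivations are inner, so $U=U'\ot U''$ as an $\fs$-module, with $B=\End U'$. If both factors had dimension greater than $1$, then $\End U$ would contain $\fs\ot\fs$, and with it a nonscalar invariant. This contradicts Schur's lemma.

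(2) By (1), $\K R(U)$ is a matrix algebra. So it is spanned by the products $b\varphi(X)b'$ with $b,b'\in R(U)$ and $X\in L$. Let $c$ be a central polynomial for it. For suitable $b,b',b_i\in R(U)$, the $1$-form $\alpha(X)=c(b\varphi(X)b',b_2,b_3,\dots)$ is nonzero, and $\alpha(L)\subset J(U)$. Suppose that $\alpha(L)\subset\E$. For any relation $\sum a_jX_j=0$ and any $Z\in V$ we get $0=\sum a_jZ(\alpha(X_j))=\alpha(\sum a_j\nabla X_j(Z))$. So $\alpha$ vanishes on $\fr V=V$, a contradiction.

(3) The span of $dJ$ is a nonzero $\fr$-stable subspace of $V^*$. The only possible proper one is $\K\theta$, in type K with $k\ge1$. It contains no nonzero exact form, since $\theta\wedge d\theta\ne0$. So $J$ contains $t_1,\dots,t_n$ with independent differentials, and $V_1=\bigoplus\K_1\ptl/\ptl t_j$. Hence the $\K$-linear relations among elements of $L$ are spanned by relations over $\K_1$. For such a relation, $\sum a_j\nabla X_j=-\sum a_j\ad X_j$ preserves $V_1$. So $\fr$ is defined over $\K_1$. Therefore so are $C=[\fr,\fr]V$ and $\ker\omega=\fr\cdot\bigwedge^2V$, and the modules built from $V$ and $C$.
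\end{proof}

For the rest of the section we assume that
\begin{equation}\label{inj}
\E\ot_\F L\to\g\quad\text{is injective.}
\end{equation}
We regard $L$ as a subspace of $\cV$, where $\cV=V/C$ in type K and $\cV=V$ otherwise. Put
\[
\cF_m(L)=\cF_m(\cV)\cap(L\ot_\F L),\qquad \Lambda_m=\lambda_m(\cF_m(L)).
\]
Each $\Lambda_m$ is an $L$-stable $\F$-subspace. For $Z\in L$, formula \eqref{lower} with $Q=\ad Z$ shows that the contraction $\iota_Z$ maps $\Lambda_m$ into $\Lambda_{m-1}$.

\begin{lemma}\label{growth}
$\Lambda_m\ne0$ for every $m\ge0$.
\end{lemma}

\begin{proof}
Elements of $\cV$ that are linearly independent over $\E$ have $\K$-linearly independent jets of high order, by the Wronskian criterion. So \eqref{inj} gives $\bigcap_m\cF_m(L)=0$. Because of the contractions, it suffices to show that every $\cF_m(L)$ is nonzero. Suppose that $\cF_m(L)=0$.

Let $0\ne u\in L\ot_\F L$. We claim that there is a product $w$ of at most $m$ operators $\ad Z$, $Z\in L$, such that $u'=(1\ot w)u$ has $\widehat{u'}\ne0$ on $L$. After at most $m-1$ contractions we have $\tau=\lambda_0(u')\ne0$. In type K, apply Lemma \ref{transfer}(2) with $\xi=\theta$. In the other types, that lemma applies unless $\tau$ is skew-symmetric. In that case choose $\gamma\in\fr$ of rank one with $(1\ot\gamma)\tau\ne0$. This tensor is decomposable, so it is not skew-symmetric. It is a $\K$-linear combination of the tensors $\lambda_0((1\ot\ad Z)u')$. So one more factor $\ad Z$ proves the claim.

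The expression $\widehat{u'}(Z_0)$ has order at most $m+2$ in $Z_0$ and in each factor of $w$. So all these elements can be chosen in a fixed finite set $\cX\subset L$ whose $(m+2)$-jets span those of $\g$. The associated graded algebra of $\g$ is finitely generated. Enlarging $\cX$, we may therefore assume that it generates an infinite-dimensional subalgebra.

Let $L_d$ be the $\F$-span of the commutators in $\cX$ of length at most $d$, and put $a_d=\dim L_d$. The finitely many maps $u\mapsto\widehat{u'}(Z_0)$ together embed $L_d\ot_\F L_d$ into a fixed number $c$ of copies of $L_{2d+m+1}$. Thus $a_d^2\le c\,a_{2d+m+1}$. The numbers $b_d=a_{d-m-1}/c$ satisfy $b_{2d}\ge b_d^2$ and are unbounded. Hence $\limsup a_d^{1/d}>1$.

On the other hand, $a_d$ grows subexponentially (cf.~[KKM]). Give the function $\ptl^\alpha X^i$, for $X\in\cX$, the weight $|\alpha|+1$. The coefficients of a commutator of length $d$ are integer polynomials of weight $2d-1$ in these functions. The number $p(j)$ of functions of weight $j$ is polynomial in $j$. So the series $\prod_j(1-z^j)^{-p(j)}$, which counts the monomials, converges for $|z|<1$. This is a contradiction.
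\end{proof}

In type K we view $\Lambda_m$ inside $S^mV^*$. A nonzero form $p$ has {\it type} $(h,s)$ if $p=\theta^sq$, where $q$ has degree $h$ and $q|_C\ne0$. In this case $\iota_{D_0}^sp$ restricts on $C$ to a nonzero multiple of $q|_C$. Therefore
\begin{equation}\label{horizontal}
\text{for each $j\le h$, some contraction of $p$ of degree $j$ is nonzero on $C$.}
\end{equation}
By multilinearity, the contracting vectors can be taken in $L$. The powers of $\theta$ filter $S^mV^*\ot\cV\ot\cV$, with factors $U_{h,s}$ for $h+s=m$. We call $L$ {\it exceptional} if it has type K and every element of $\Lambda_6$ is divisible by $\theta^3$.

\begin{lemma}\label{large}
Suppose that $L$ is not exceptional. Then there are a large irreducible module $U_*$, a nonzero $L$-stable $\F$-subspace $\Lambda_*\subset U_*$, and $\K$-linear $\fs$-homomorphisms $\kappa_U:U_*\to\End_\K U$, one for each irreducible module $U$, with the following properties.

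(1) $\kappa_U\ne0$ if and only if $U$ is large.

(2) For each $\lambda\in\Lambda_*$, a single element of $\cU(L)$ acts as $\kappa_U(\lambda)$ on every $U$.

\noindent Moreover, $J(U)\not\subset\E$ for every large $U$.
\end{lemma}

\begin{proof}
In each case we also construct a nonzero $\K$-linear map $\varphi:V\to U_*$ with $\varphi(L)\subset\Lambda_*$. Since a nonzero $\kappa_U$ is injective, the last assertion then follows from Lemma \ref{scalars}(2) applied to $\kappa_U\varphi$.

{\it Type H.} Identify $V$ with $V^*$ by $\omega$. Then $\lambda_2(u)$ is symmetric in its two derivative indices together with the second vector index. By \eqref{leibniz} the same holds with the first vector index. So $\Lambda_2$ lies in the span $U_*\cong S^4V$ of the tensors $\xi^2\ot\xi^\sharp\ot\xi^\sharp$. Take $\Lambda_*=\Lambda_2$, define $\kappa_U$ by \eqref{op2}, and put $\varphi(X)=\iota_X\mu$ with $0\ne\mu\in\Lambda_3$.

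{\it Type K.} The map $\delta\ot\delta$ sends $\cF_4(V/C)$ into $\cF_2(V)$. On leading terms it is $\xi^4\mapsto-\xi^2\ot\xi^\sharp\ot\xi^\sharp$. So for $u\in\cF_4(L)$, the action of $\widehat u$ on tensors is the image of $\lambda_4(u)$ under $\xi^4\mapsto\rho(\xi^\sharp\ot\xi)^2$. On an irreducible module this operator depends only on $\xi|_C$. This defines $\kappa_U$ on $U_*=U_{4,0}$. Let $\Lambda_*$ be the restriction of $\Lambda_4$ to $C$. Some $p\in\Lambda_6$ has type $(h,s)$ with $h\ge4$. By \eqref{horizontal}, the map $\varphi(X)=(\iota_X\iota_Yp)|_C$ is nonzero for some $Y\in L$.

{\it Types W and S.} For $0\ne\xi\in V^*$ put
\[
B_\xi=\{\tau\in V\ot V\mid \xi^m\ot\tau\in\K\Lambda_m\text{ for all }m\}.
\]
The graded dual of $\bigoplus\K\Lambda_m$ is a quotient of the $S(V)$-module $S(V)\ot V^*\ot V^*$. It is infinite-dimensional by Lemma \ref{growth}. By the Nullstellensatz it has a nonzero fiber at some $\xi\ne0$, which means that $B_\xi\ne0$. Also $gB_\xi=B_{g\xi}$ for $g\in SL(V)$.

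Choose a Borel subgroup fixing the line $\K\xi$, and let $v,w$ be the first two vectors of a basis adapted to its flag. Then $\xi(v)=0$. The eigenvectors of this subgroup in $V\ot V$ are the multiples of $v\ot v$ and of $\tau=v\ot w-w\ot v$. So $B_\xi$ contains one of these two tensors.

Suppose that $\tau\in B_\xi$, so that $\xi\ot\tau\in\K\Lambda_1$. The operators $\widehat u$ with $u\in\cF_1(L)$ preserve $L$. By \eqref{lower} and \eqref{op1}, each $B_\eta$ is therefore stable under $1\ot\gamma_\eta$, where $\gamma_\eta=(\eta(w)v-\eta(v)w)\ot\xi$. Take $\eta=g\xi$ for a general $g\in SL(V)$. Then $\eta$ does not vanish on $\K v+\K w$, and $\xi$ does not vanish on $\K gv+\K gw$. So $(1\ot\gamma_\eta)g\tau$ is a nonzero decomposable tensor in $B_\eta$. Hence $B_\xi$ contains such a tensor too. By the Borel fixed point theorem it contains a decomposable eigenvector. Thus $v\ot v\in B_\xi$ in all cases.

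It follows that $\K\Lambda_2$ contains the irreducible module $U_*$ spanned by all $\xi^2\ot v\ot v$ with $\xi(v)=0$. Define $\kappa_U$ by \eqref{op2}. The dimension of $U_*$ is $n^2(n-1)(n+3)/4$. The other irreducible summands of $S^2V^*\ot V\ot V$ are $\K$, $\mathfrak{sl}(V)$ and the summands of $S^2V^*\ot\bigwedge^2V$, and all of them have smaller dimension.

The operators $\widehat u$ with $u\in\cF_2(L)$ preserve each summand. On $U_*$ they generate $\End_\K U_*$ over $\K$, by Lemma \ref{scalars}(1). A central polynomial now gives an element $Q\in\cU(L)$ that acts as a nonzero scalar on $U_*$ and as zero on the other summands. Take $\Lambda_*=\Lambda_2\cap U_*$ and $\varphi(X)=Q\,\iota_X\mu$ with $\mu\in\Lambda_3$. Since $\xi^3\ot v\ot v\in\K\Lambda_3$, we can choose $\mu$ so that $\varphi\ne0$.
\end{proof}

\begin{lemma}\label{separate}
Suppose that $L$ has type W, S or K and is not exceptional. Let $U_0$ be a large irreducible module.

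(1) Let $U_1$ be an irreducible module that is not $\fr$-isomorphic to $U_0$. Then some element of $\cU(L)$ acts as a nonzero scalar on $U_0$ and as zero on $U_1$.

(2) Put $N_j=S^jV^*\ot\cV\ot\cV$. Let $N\subset N_m$ be a $\g$-stable $\K$-subspace and $\psi:N\to U_0$ a $\K$-linear $\g$-homomorphism. Suppose that $N_0,\dots,N_{m-1}$ and $N_m/N$ are filtered by irreducible modules not $\fr$-isomorphic to $U_0$. Suppose also that some $u\in\cF_m(\cV)\cap(\g\ot_\F\g)$ has $\lambda_m(u)\in N\setminus\ker\psi$. Then $\psi(\Lambda_m\cap N)\ne0$.
\end{lemma}

\begin{proof}
(1) Put $U=U_0\oplus U_1$, $J=J(U_*)$ and $\K_1=\Frac J$. By Lemma \ref{scalars}(3), $U$ has an $L$-stable $\K_1$-form, and all elements of $R(U)$ are defined over $\K_1$. Let $\cE\subset R(U)$ be the nonunital algebra generated by the pairs $(\kappa_{U_0}(\lambda),\kappa_{U_1}(\lambda))$ with $\lambda\in\Lambda_*$. By \eqref{Jmodule}, $\Lambda_*$ is a $J$-module, and hence so is $\cE$.

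By Lemma \ref{scalars}(1), the projection of $\K\cE$ to $\End_\K U_i$ is onto if $U_i$ is large, and it is zero otherwise. So $\K\cE$ is semisimple. Its identity element $\varepsilon$ is the projection onto the large summands, which is defined over $\K_1$. Hence $\varepsilon\in\K_1\cE$, and $aJ\varepsilon\subset\cE$ for some $0\ne a\in J$. If $U_1$ is not large, we are done.

Otherwise $aJ\subset J(U)$. The relations $\sum a_jX_j=0$ with $a_j\in aJ$ span all relations, so $\K R(U)$ contains $\rho(\fr)$. By the density theorem it contains the projection onto $U_0$. This projection is defined over $\K_1$, so it lies in $\K_1R(U)$. Multiplying by a suitable nonzero element of $aJ$ brings it into $R(U)$.

(2) Multiply elements given by (1) for all the factors of the filtrations, and take a high power. We obtain $Q\in\cU(L)$ that acts as a nonzero scalar on $U_0$ and maps $\g\ot_\F\g$ into $\lambda_m^{-1}(N)\subset\cF_m(\cV)$. The bidifferential operator
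\[
(X,Y)\mapsto\psi\lambda_m(Q(X\ot Y))
\]
is nonzero on $\g$, as we see by applying it to $u$. By Lemma \ref{transfer}(1) it is nonzero on $L$.
\end{proof}

Let $\cM$ be the source of $\delta$ over $\K$. In types W, S, H, K it is $V$, $\bigwedge^2V$, $V$, $V/C$, and in each case it is irreducible. Let $M_0\subset\cM$ be the $\F$-span of the elements
\[
X,\qquad X\wedge Y,\qquad\omega(Y,Z)X,\qquad\theta(X)\qquad\qquad(X,Y,Z\in L),
\]
respectively. By \eqref{brackets} we have $\delta(M_0)\subset L$. The next lemma is the goal of this section.

\begin{lemma}\label{key}
There is an irreducible module $U$ such that $A=J(U)$ is not contained in $\E$ and $M_0$ contains a nonzero $(A,L)$-submodule of $\cM$.
\end{lemma}

\begin{proof}
{\it Type H.} The module $U=S^2V$ is large, so $A\not\subset\E$. By \eqref{Jmodule}, the $\F$-span of the $X\ot X$ with $X\in L$ is an $(A,L)$-module. Hence so is the span of their contractions $\omega(X,Z)X$ with $Z\in L$.

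{\it Type S.} Let $U$ be the traceless part of $V^*\ot\bigwedge^2V$. It is large, and it is not $\fr$-isomorphic to $S^2V$ or $\bigwedge^2V$. Apply Lemma \ref{separate}(2) with $m=1$, the projection $\psi:N_1\to U$, and $u=\ptl_1\ot x_3\ptl_2-x_3\ptl_1\ot\ptl_2$. We find that $\psi(\Lambda_1)$ is nonzero, and it is an $(A,L)$-module by \eqref{Jmodule}. Both traces vanish on $\Lambda_1$, by \eqref{leibniz} and because $\dv L=0$. So for $u=\sum X_i\ot Y_i\in\cF_1(L)$ and $Z\in L$ we have
\begin{equation}\label{opS}
\iota_Z\psi(\lambda_1(u))=\sum X_i\wedge[Z,Y_i]\in M_0 .
\end{equation}
These elements span the required submodule.

{\it Type W.} Apply Lemma \ref{separate}(2) with $m=4$, $u=(1\ot x_1-x_1\ot1)^4(\ptl_1\ot\ptl_1)$ and
\[
\psi:N_4\to S^2V^*,\qquad\psi(\xi^4\ot v\ot w)=\xi(v)\xi(w)\xi^2 .
\]
The hypothesis on the factors holds because the identity of $\mathfrak{gl}(V)$ acts on $N_j$ as $2-j$. We obtain $\mu\in\Lambda_4$ with $\psi(\mu)\ne0$. For $X,Y\in L$, formula \eqref{op2} attaches to $\iota_X\iota_Y\mu\in\Lambda_2$ an element of $R(V)$ with trace $-2\psi(\mu)(X,Y)$. Fixing a suitable $Y$, we get $J(V)\not\subset\E$ from Lemma \ref{scalars}(2). By \eqref{Jmodule}, $M_0=L$ is a $J(V)$-module.

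{\it Type K.} First we find, in some $\Lambda_m$, an element $p$ of type $(h,s)$ with $s\ge3$. If $L$ is exceptional, any nonzero element of $\Lambda_6$ will do. Otherwise apply Lemma \ref{separate}(2) with $m=5$, $N=\theta^3S^2V^*$ and the projection $\psi:N\to U_{2,3}$. A suitable $u$ exists because $\g=\cO$, so that every symmetric form with coefficients in $\cO$ is a leading term.

Next we lower $h$ while keeping $s$. Suppose that $h\ge2$. By \eqref{horizontal}, the restriction of $\Lambda_2$ to $C$ is nonzero, and by irreducibility it spans $S^2C^*$. By \eqref{opK}, the second order symbols of the operators $\widehat u$, $u\in\cF_2(L)$, then span $S^2C$. These operators preserve $L$, and $\theta$ vanishes on $C$. So \eqref{lower}, with a suitable $Q=\widehat u$, turns $p$ into an element of $\Lambda_{m-2}$ of type $(h-2,s)$.

Suppose that $h=1$. Contracting $p$ repeatedly with some $X\in L$ such that $\theta(X)\ne0$, we get an element of $\Lambda_2$ of type $(1,1)$. Consider the $u\in\cF_2(L)$ for which $\theta$ divides $\lambda_2(u)$. By \eqref{opK}, the operators $\widehat u$ have order at most $1$, with symbols $(k+3)\pi^{cd}p_{0c}D_d$. These symbols span a nonzero $L$-stable subspace of $C$, which must be $C$. So \eqref{lower} turns $p$ into an element of type $(0,s)$.

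After further contractions we have $0\ne a\theta^3\in\Lambda_3$. Then $a\theta(X)\theta^2\in\Lambda_2$ for $X\in L$, and \eqref{opK} gives $-(k+2)a\theta(X)\in R(V/C)$. By Lemma \ref{scalars}(2), $J(V/C)\not\subset\E$. By \eqref{Jmodule}, $M_0$ is a $J(V/C)$-module.
\end{proof}

\section{Main Theorem}

\begin{theorem}\label{main}
Let $\F$ be a field of characteristic $0$.

(1) For every Cartan datum $\cD$, the Lie algebra $L(\cD)$ is simple, has finite rank, and is infinite-dimensional over its centroid.

(2) Every simple Lie algebra of finite rank over $\F$ that is infinite-dimensional over its centroid is isomorphic to some $L(\cD)$.

(3) Every isomorphism $L(\cD)\to L(\cD')$ is induced by a unique isomorphism $\cD\to\cD'$. In particular, $\cD$ and $\cD'$ then have the same type and rank, and $\mathrm{Aut}\,L(\cD)=\mathrm{Aut}\,\cD$.
\end{theorem}

\begin{proof}
{\it Proof of (1).} By Lemma \ref{chart}, $L=L(\cD)$ is a dense subalgebra of some $\g$. So it is nonabelian and has finite rank. Once we know that it is simple, Lemma \ref{transfer}(3) shows that it is infinite-dimensional over its centroid.

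For $b\in A$ and $y,y'\in M$ put
\begin{equation}\label{uN}
u_m(b;y,y')=\sum_{j=0}^m(-1)^j\binom mj\,\delta(b^jy)\ot\delta(b^{m-j}y')\in L\ot_\F L .
\end{equation}
These elements are analogues of the differentiators of Billig and Futorny [BF]. Recall that $\delta$ has order $r$ and symbol $\sigma$. For $m\ge2r$, the element $u_m$ lies in $\cF_{m-2r}(V)$, and its leading term is
\begin{equation}\label{leaduN}
(-1)^rm!\;\xi^{m-2r}\ot\sigma(\xi)y\ot\sigma(\xi)y',\qquad\text{where }\xi=db .
\end{equation}

Let $I$ be a nonzero ideal of $L$. Then $M'=\{y\in M\mid\delta(Ay)\subset I\}$ is an $(A,L)$-submodule of $M$. We show that $M'\ne0$. Take $0\ne Z\in I$ and $b\in A$ with $\xi(Z)=Z(b)\ne0$. In types W, S, H take $m=2,3,4$, respectively, and write $u_m=\sum X_i\ot Y_i$. Form the element $\sum[X_i,[Y_i,Z]]$ of $I$ in types W and H, and $\sum[X_i,[Z,Y_i]]$ in type S. By \eqref{op2}, \eqref{opS} and \eqref{brackets}, it is a nonzero rational multiple of $\delta(y'')$, where $y''\in M$ is, in types W, S, H respectively,
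\[
\xi(Z)\big(\xi(y)y'+\xi(y')y\big),\qquad\xi(Z)\,\sigma(\xi)y\wedge\sigma(\xi)y',\qquad\omega(\sigma(\xi)y',Z)\,\sigma(\xi)y .
\]
Each expression is $A$-linear in $y$, so $y''\in M'$. By \eqref{symbols} it is nonzero for suitable $y,y'$; in type S this uses $n\ge3$.

In type K, the elements $(1\ot b-b\ot1)^2(f\ot g)\in\cF_2(V/C)$ have leading terms $2(db)^2\ot f\ot g$. These span $S^2T^*\ot_AP\ot_AP$ over $\F$, and this module contains $a\theta^2$ for all $a\in A$. By \eqref{opK}, multiplication by $a$ on $P$ is induced by an element of $\cU(L)$. Hence $\theta(I)\subset M'$.

Since $\K\ot_AM$ is irreducible, $M'$ has the same rank as $M$. Lemma \ref{ring}(2) gives $M'=M$, so $I=L$.

\medskip
{\it Proof of (2).} Let $L$ be as in the statement. We use two classical results, valid over an algebraically closed field $\E$ of characteristic $0$.
\begin{itemize}
\item[(a)] If a Lie algebra has a subalgebra of finite codimension $n$, then it has a transitive homomorphism to $W_n$ under which this subalgebra is the preimage of the fields vanishing at the origin ([GS], [B]).
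\item[(b)] Let $\g$ be an infinite-dimensional closed transitive subalgebra of $W_n$ in which the fields vanishing at the origin form a maximal subalgebra. After a change of coordinates, $\g$ is one of $W_n,S_n,H_n,K_n$, or the extension of $S_n$ or $H_n$ by the Euler field (Cartan; see [Gu]).
\end{itemize}

{\bf Claim 1.} {\it $L$ is a dense subalgebra of $W_n$, $S_n$, $H_n$ or $K_n$ over some field $\E$.}

Choose an embedding $L\subset\Der_\F\E$ for which $n=\dim_\E\E L$ is minimal. Derivations extend uniquely to algebraic extensions, so we may take $\E$ algebraically closed. If $\sum a_iX_i=\sum b_jY_j=0$, then expanding the bracket of these two sums gives $\sum a_ib_j[X_i,Y_j]=0$. So the kernel of $\E\ot_\F L\to\E L$ is a subalgebra of codimension $n$. It is maximal: by (a), a proper subalgebra of smaller codimension $n'$ would embed the simple algebra $L$ into $W_{n'}$, against the choice of $n$.

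By (a), $L$ embeds into $W_n$. Let $\g$ be the closure of its $\E$-span there. If $\g$ were finite-dimensional, the primitive algebra generated by $\ad L$ would satisfy a polynomial identity. By Kaplansky's theorem, $L$ would then be finite-dimensional over its centroid. So (b) applies. The two extensions do not occur because $L=[L,L]$. This proves Claim 1.

By Lemma \ref{transfer}(3), condition \eqref{inj} holds when we take the centroid as the ground field. Lemma \ref{key} now gives an $L$-stable algebra $A\subset\K$ with $A\not\subset\E$, and a nonzero $(A,L)$-module $M'\subset M_0$. By Lemma \ref{scalars}(3), $dA$ spans $V^*$, so $L$ acts faithfully on $A$.

{\bf Claim 2.} {\it $\delta(M')=L$, and $A$ is $L$-simple.}

First, $\delta$ does not vanish on any nonzero $A$-submodule of $\cM$. In type K it is injective. In the other types, $\delta(Ay)=0$ implies $\sigma(da)y=0$ for all $a\in A$. Then $\sigma(\xi)y=0$ for all $\xi$, and $y=0$ by \eqref{symbols}.

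Let $I$ be a nonzero $L$-stable ideal of $A$. Then $\delta(I^3M')$ is a nonzero ideal of $L$, so it equals $L$. As $\delta$ has order at most $2$, we have $[[[\delta,a_1],a_2],a_3]=0$. For $a_i\in I$ and $y\in M'$ this gives $\delta(a_1a_2a_3y)\in I\delta(M')$. Thus $L\subset IL$, and so $L(A)\subset I$. Lemma \ref{ring}(1) proves Claim 2.

{\bf Claim 3.} {\it The pair $(A,T)$ with $T=AL$ carries a Cartan datum $\cD$ such that $L=L(\cD)$.}

By Lemma \ref{scalars}(3), $T$ has rank $n$ and $\K\ot_AT=V$. By Lemma \ref{ring}(3), $T$ is finitely generated and projective. If $\g=W_n$, including $n=1$, this is a datum of type W. If $\g=S_n$ with $n\ge3$, then $\dv(aX)=X(a)\in A$ for $a\in A$ and $X\in L$. So $\dv$ restricts to $T$ and gives a datum of type S.

If $\g=H_n$, let $P\subset\K$ be the $A$-module generated by $\omega(L,L)$. It is stable under $L$, and hence under $T$, so it has a flat connection. If $\g=K_n$ with $n\ge3$, put $C_A=T\cap C$ and $P=T/C_A$. In both cases $P$ is a finitely generated torsion-free $(A,L)$-module. It has rank one by Lemma \ref{scalars}(3), so it is invertible by Lemma \ref{ring}(2). The maps $T\to\Hom_A(T,P)$ and $C_A\to\Hom_A(C_A,P)$, given by $\omega$ and by the Levi form, are injective homomorphisms between $(A,L)$-modules of the same rank. By Lemma \ref{ring}(2) they are bijective. So we obtain a datum of type H or K.

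In every case the module of the datum is $M=AM_0\subset\cM$, and its map $\delta$ is the restriction of the one on $\cM$. As $\cM$ is irreducible, $M'\subset M$ has full rank. Hence $M'=M$ by Lemma \ref{ring}(2), and $L(\cD)=\delta(M')=L$. This proves Claim 3 and part (2).

\medskip
{\it Proof of (3).} Use the given isomorphism to identify $L(\cD)=L(\cD')=L$. Primes mark the objects belonging to $\cD'$. Put $\K'=\Frac A'$. The algebra $B=\K'\ot_\F A$ acts on $\Hom_\F(M,\K')$ by $((c\ot a)\varphi)(y)=c\,\varphi(ay)$. Let $\Phi$ be the space of maps $\xi\circ\delta$, where $\xi$ is a $\K'$-linear form on $\K'T'$. It is nonzero and finite-dimensional over $\K'$.

{\bf Claim 4.} {\it There is an $L$-equivariant algebra embedding $\chi:A\to\K'$.}

Let $a\in A$. With respect to $\cD$, the element $u=u_7(a;y,y')$ lies in $\cF_3(V)$. So $\widehat u=0$ on $L$, by Lemma \ref{formulas}(1). This last statement involves only the bracket of $L$. Applying Lemma \ref{transfer}(2) to $\cD'$, we get
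\begin{equation}\label{quadratic}
\sum_{j=0}^7(-1)^j\binom7j\varphi(a^jy)\,\varphi(a^{7-j}y')=0\qquad(\varphi\in\Phi,\ y,y'\in M).
\end{equation}
Let $\varphi\ne0$. Fixing $y'$ with $\varphi(y')\ne0$ shows that $\K'[a]\varphi$ is finite-dimensional. By \eqref{quadratic}, $(1\ot a-a\ot1)^7$ kills its tensor square. Hence $a$ has only one eigenvalue on $\K'[a]\varphi$, and taking the trace shows that it lies in $\K'$. The same applies to sums of elements of $\Phi$, so this eigenvalue $\chi(a)$ does not depend on $\varphi$.

Let $\mathfrak{p}$ be the radical of the annihilator of $\Phi$ in $B$. It is a proper ideal containing every $1\ot a-\chi(a)\ot1$. So $B/\mathfrak{p}=\K'$, and $\chi$ is a homomorphism. The action $(X\varphi)(y)=X(\varphi(y))-\varphi(Xy)$ of $L$ preserves $\Phi$, because $\delta$ is equivariant. So the annihilator of $\Phi$ is $L$-stable, and in characteristic $0$ so is its radical. Hence $\chi$ is equivariant. It is injective because $A$ is $L$-simple. This proves Claim 4.

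Identify $A$ with $\chi(A)$. Restricting derivations to $A$ gives a surjection $\K'T'\to\K'\ot_AT$, so $n\le n'$. By symmetry $n=n'$, and the surjection is bijective.

{\bf Claim 5.} {\it $A\subset A'$.}

Choose $t_1,\dots,t_n\in A$ with independent differentials. Let $\mathcal{P}$ be the set of differential operators in the $\ptl/\ptl t_j$, with coefficients in $\K'$, that map $A$ into $A'$. It contains the operators $a\mapsto\delta(ay)(a')$ for $y\in M$ and $a'\in A'$, so it is nonzero. It is stable under composition on the right with $t_j$, so $\K'\mathcal{P}$ is stable under $Q\mapsto[Q,t_j]$. Therefore $1\in\K'\mathcal{P}$. Clearing denominators, we see that the $L$-stable ideal $\{c\in A'\mid cA\subset A'\}$ of $A'$ is nonzero. So it contains $1$, which proves Claim 5.

{\bf Claim 6.} {\it An $L$-equivariant algebra endomorphism $\psi$ of $A$ is the identity.}

Take $t\in A$ with $dt\ne0$. Since $\psi$ is injective, the map $\varphi(y)=\delta(y)(\psi(t))=\psi(\delta(y)(t))$ is nonzero. For $a\in A$ we have $\sum_j(-1)^j\binom3ja^{3-j}\delta(a^jy)=0$. Evaluating on $\psi(t)$ shows that $\varphi\in\Hom_\F(M,\Frac A)$ is a generalized eigenvector of $a$ with eigenvalue $a$. Evaluating on $t$ and applying $\psi$ shows that the eigenvalue is also $\psi(a)$. This proves Claim 6.

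By Claims 4--6 and symmetry, there is exactly one $L$-equivariant isomorphism $A\to A'$. It identifies $T=AL$ with $T'$. The isotropy algebra $\fr$ depends only on the action of $L$ on $A$, and it distinguishes the four types. It remains to recover the structure from $L$.

In type S, we have $\dv(aX)=X(a)$ for $X\in L$. In type K, the module $C$ is the intersection of $T$ with $[\fr,\fr]V$. In type H, the kernel of the surjection $\omega:\bigwedge_A^2T\to P$ is the intersection of $\bigwedge_A^2T$ with $\fr\cdot\bigwedge^2V$. So a unique isomorphism $P\to P'$ takes $\omega$ to $\omega'$. It commutes with $L$, because both forms are $L$-invariant. Hence it commutes with $T=AL$.
\end{proof}

\begin{corollary}
Let $\F$ be algebraically closed. An infinite-dimensional simple Lie algebra over $\F$ has a proper subalgebra of finite codimension if and only if it is isomorphic to $L(\cD)$ for a Cartan datum whose algebra $A$ has an ideal of codimension one.
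\end{corollary}

\begin{proof}
If $A$ has such an ideal, apply Lemma \ref{chart} with $\E=\F$. The elements of $L(\cD)$ vanishing at the origin form a subalgebra of codimension $n$.

Conversely, take a maximal subalgebra of finite codimension. By (a) and (b), the algebra is dense in one of the four formal algebras over $\E=\F$. The proof of Theorem \ref{main}(2) then produces a datum with $A=J(U)$. The module $U$ has a free $\cO$-form stable under $\cU(L)$, so $A\subset\cO$. Evaluation at the origin gives an ideal of codimension one.
\end{proof}

\begin{remark}
Consider a simple algebra ${\cal K}(\vec\ell,\sigma,\Gamma,{\cal J})$ of [SX]. We use the notation of that paper, with $\sigma_0=0$ and $k=\ell_1+\dots+\ell_6$. Its bracket is the Jacobi bracket on the semigroup algebra $A$ given by
\[
[u,v]=\Pi(du,dv)+2u\,\ptl_0(v)-2v\,\ptl_0(u),\qquad\Pi=\sum_{p=1}^kx^{\sigma_p}\ptl_p\wedge\ptl_{\bar p}+\ptl_0\wedge\ptl .
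\]
Let $T$ be the $A$-span of $\ptl_0,\dots,\ptl_{2k}$ and $\ptl$. The algebra $A$ is $T$-simple (cf.~[SXZ]). A transitive Jacobi bracket comes from a contact structure in odd rank and from a twisted symplectic form in even rank [K].

If $\ell_2=\ell_3=\ell_5=0$, then $\ptl\in\sum A\ptl_q$, and the datum has type K and rank $2k+1$. Otherwise some $\ptl_p$ with $p\ne0$ is a mixed operator. An equation $\ptl=\sum c_q\ptl_q$ would then give $c_p=0$ when applied to $t_p$, and $c_p=1$ when applied to $x^{a_{[p]}}$ with $a\ne0$. So $T$ has rank $2k+2$, and the datum has type H. By Theorem \ref{main}(3), these last algebras are not isomorphic to the contact algebra of any datum. In both cases, every Lie isomorphism between two of the algebras is induced by an isomorphism of the semigroup algebras that preserves the geometric structure.
\end{remark}

\vspace{0.5cm}
\noindent{\Large\bf References}

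\begin{description}
\item[{[B]}] R. J. Blattner, Induced and produced representations of Lie algebras, {\it Trans. Amer. Math. Soc.} {\bf 144} (1969), 457--474.
\item[{[BB]}] J. Bell and L. Buzaglo, Maximal dimensional subalgebras of general Cartan type Lie algebras, arXiv:2311.06001.
\item[{[BF]}] Y. Billig and V. Futorny, Classification of irreducible representations of Lie algebra of vector fields on a torus, {\it J. Reine Angew. Math.} {\bf 720} (2016), 199--216.
\item[{[BI]}] L. Buzaglo and C. Ingalls, Lie subalgebras of vector fields on curves, arXiv:2606.21748.
\item[{[D]}] A. S. Dzhumadil'daev, Simple Lie algebras with a subalgebra of codimension one, {\it Russian Math. Surveys} {\bf 40} (1985), no.~1, 215--216.
\item[{[F]}] E. Formanek, Central polynomials for matrix rings, {\it J. Algebra} {\bf 23} (1972), 129--132.
\item[{[Gr]}] J. Grabowski, Local Lie algebra determines base manifold, arXiv:math/0506565.
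\item[{[GS]}] V. Guillemin and S. Sternberg, An algebraic model of transitive differential geometry, {\it Bull. Amer. Math. Soc.} {\bf 70} (1964), 16--47.
\item[{[Gu]}] V. Guillemin, Infinite dimensional primitive Lie algebras, {\it J. Differential Geom.} {\bf 4} (1970), 257--282.
\item[{[J]}] D. A. Jordan, On the ideals of a Lie algebra of derivations, {\it J. London Math. Soc.} (2) {\bf 33} (1986), 33--39.
\item[{[K]}] A. A. Kirillov, Local Lie algebras, {\it Russian Math. Surveys} {\bf 31} (1976), no.~4, 55--75.
\item[{[KKM]}] A. A. Kirillov, M. L. Kontsevich and A. I. Molev, Algebras of intermediate growth, {\it Selecta Math. Soviet.} {\bf 9} (1990), 137--153.
\item[{[M]}] O. Mathieu, Classification of simple graded Lie algebras of finite growth, {\it Invent. Math.} {\bf 108} (1992), 455--519.
\item[{[O]}] J. M. Osborn, New simple infinite-dimensional Lie algebras of characteristic 0, {\it J. Algebra} {\bf 185} (1996), 820--835.
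\item[{[OZ]}] J. M. Osborn and K. Zhao, Generalized Cartan type K Lie algebras in characteristic 0, {\it Comm. Algebra} {\bf 25} (1997), 3325--3360.
\item[{[Pa]}] D. S. Passman, Simple Lie algebras of Witt type, {\it J. Algebra} {\bf 206} (1998), 682--692.
\item[{[Po]}] E. C. Posner, Differentiably simple rings, {\it Proc. Amer. Math. Soc.} {\bf 11} (1960), 337--343.
\item[{[R1]}] Yu. P. Razmyslov, On a problem of Kaplansky, {\it Math. USSR-Izv.} {\bf 7} (1973), 479--496.
\item[{[R2]}] Yu. P. Razmyslov, Simple Lie algebras satisfying the standard Lie identity of degree 5, {\it Math. USSR-Izv.} {\bf 26} (1986), 553--590.
\item[{[R3]}] Yu. P. Razmyslov, Simple Lie algebras in varieties generated by Lie algebras of Cartan type, {\it Math. USSR-Izv.} {\bf 31} (1988), 541--573.
\item[{[Si]}] T. Siebert, Lie algebras of derivations and affine algebraic geometry over fields of characteristic 0, {\it Math. Ann.} {\bf 305} (1996), 271--286.
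\item[{[Sk1]}] S. Skryabin, An algebraic approach to the Lie algebras of Cartan type, {\it Comm. Algebra} {\bf 21} (1993), 1229--1336.
\item[{[Sk2]}] S. Skryabin, Algebraic characterization of differential geometric structures, {\it J. Lie Theory} {\bf 18} (2008), 775--810.
\item[{[SX]}] Y. Su and X. Xu, Structure of contact Lie algebras related to locally-finite derivations, arXiv preprint, August 2001.
\item[{[SXZ]}] Y. Su, X. Xu and H. Zhang, Derivation-simple algebras and the structures of Lie algebras of Witt type, {\it J. Algebra} {\bf 233} (2000), 642--662.
\item[{[X]}] X. Xu, New generalized simple Lie algebras of Cartan type over a field with characteristic 0, {\it J. Algebra} {\bf 224} (2000), 23--58.
\end{description}

\end{document}
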